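\documentclass[a4paper]{article}
\usepackage[UKenglish]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[authoryear,round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\gm}{gm}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Pointwise rate and asymptotic bias of least squares in\\ multivariate isotonic regression}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the least squares estimator of a coordinatewise non-decreasing regression function on $[0,1]^d$, $d\ge2$, with uniform random design and Gaussian errors. In every dimension it attains the rate $n^{-1/(d+2)}$ at interior points where the function is smooth with positive partial derivatives. We also find the first order behaviour of its linear functionals. They have a bias of order $n^{-1/2}(\log n)^{3/4}$ for $d=2$ and $n^{-1/d}$ for $d\ge3$, which is expressed through the geometric mean of the partial derivatives. The same quantity determines the expected number of distinct fitted values. The proofs bound the derivative of the least squares criterion at the estimator by perturbing the true function, and they localise this bound by comparison with a curved regression function.
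\end{abstract}

\section{Introduction}

Monotonicity is often a credible assumption on a regression function, and it makes least squares estimation possible without a smoothing parameter. For a single covariate the resulting estimator is well understood. It converges pointwise at the rate $n^{-1/3}$, see \citet{Brunk1970}. The estimator for several covariates goes back to \citet{Brunk1955}, but far less is known about it. Its min-max formula involves all upper and lower subsets of the cube, and these families are too large for the usual localisation arguments.

A shape constrained estimator lies on the boundary of the parameter space, so it does not solve a score equation. \citet{Nickl2007} found a substitute, which \citet{Soehl2015} developed for the Grenander estimator. If the \emph{true} function can be perturbed by $\pm\eta h$ without leaving the model, then the derivative of the criterion at the estimator in the direction $h$ is bounded by the derivative in the direction of the estimation error. The latter is of second order. For the Grenander estimator it is $O_P(n^{-2/3})$, which gives uniform central limit theorems and hence the plug-in property for linear functionals.

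We apply this idea to multivariate isotonic regression. The derivative is now of order $n^{-1/d}$, up to logarithms. This is too large for a central limit theorem at the true value, but it is negligible on the scale $n^{-1/(d+2)}$ of pointwise estimation. Our first main result is that the least squares estimator attains this pointwise rate for every $d\ge2$. The second evaluates the derivative to first order. It shows that the plug-in property fails for every $d\ge2$, and by how much.

\citet{HPW1973} proved consistency of the bivariate estimator. Global risk bounds of order $n^{-1/d}$, up to logarithms, were obtained by \citet{CGS2018} for $d=2$ and by \citet{HWCS2019} in general. A pointwise theory has been developed for a different estimator, in which the min-max formula is restricted to rectangles. These block estimators were introduced by \citet{FLN2020} and studied by \citet{DengZhang2020}. \citet{HanZhang2020} showed that they converge at the locally minimax rate $n^{-1/(d+2)}$ and derived the limit law, which \citet{DHZ2021} turned into confidence intervals. To our knowledge it has remained open whether least squares attains this rate in any dimension $d\ge2$, and no limit theorem is known for its linear functionals.

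Section~\ref{sec:results} contains the results and Section~\ref{sec:discussion} discusses them. Section~\ref{sec:deriv} treats the derivative of the criterion. Section~\ref{sec:bounds} provides preliminary bounds and a variance inequality. The main results are proved in Section~\ref{sec:proofs}.

\section{Main results}\label{sec:results}

Fix $d\ge2$ and order $\mathbb R^d$ coordinatewise. A function is \emph{isotonic} if it is non-decreasing for this order. We observe
\[
Y_i=f_0(X_i)+\eps_i,\qquad i=1,\dots,n,
\]
where $f_0:[0,1]^d\to\mathbb R$ is isotonic, the $X_i$ are uniform on $[0,1]^d$, the $\eps_i$ are standard normal, and all these variables are independent. The least squares estimator $\hat f_n$ minimises $\sum_i(Y_i-f(X_i))^2$ over isotonic $f$. It is unique at the design points. Elsewhere we allow any measurable isotonic extension with values in $[\min_iY_i,\max_iY_i]$.

\begin{theorem}\label{thm:point}
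Let $f_0$ be isotonic. Suppose that it is twice continuously differentiable near $x_0\in(0,1)^d$ and that $\partial_kf_0(x_0)>0$ for $k=1,\dots,d$. Then
\[
\E\big(\hat f_n(x_0)-f_0(x_0)\big)^2=O\big(n^{-2/(d+2)}\big).
\]
\end{theorem}

Away from $x_0$ nothing is assumed beyond monotonicity. For the second result let $\gm(p)=(p_1\cdots p_d)^{1/d}$ be the geometric mean, and let $C^1_+$ be the set of $f\in C^1([0,1]^d)$ whose partial derivatives are strictly positive on the closed cube. For $f\in C^1_+$ and $h\in C^1([0,1]^d)$ put
\[
\Phi(f)=\int_{[0,1]^d}\gm(\nabla f),\qquad
D\Phi(f)[h]=\frac1d\int_{[0,1]^d}\gm(\nabla f)\sum_{k=1}^d\frac{\partial_kh}{\partial_kf}.
\]

\begin{theorem}\label{thm:bias}
There are a sequence $a_n$, depending only on $d$, and constants $c_d\in(0,\infty)$ with
\[
a_n\asymp\sqrt n\,(\log n)^{3/4}\quad(d=2),\qquad a_n\sim c_d\,n^{1-1/d}\quad(d\ge3),
\]
such that the following holds. If $f_0\in C^1_+$ and $\mathcal H$ is relatively compact in $C^1([0,1]^d)$, then
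\[
\sup_{h\in\mathcal H}\bigg|\frac1{a_n}\sum_{i=1}^nh(X_i)\big(\hat f_n(X_i)-Y_i\big)-D\Phi(f_0)[h]\bigg|\to0
\]
in probability. For every $h\in C^1([0,1]^d)$,
\[
\frac1n\sum_{i=1}^nh(X_i)\big(\hat f_n(X_i)-f_0(X_i)\big)=\frac{a_n}n\big(D\Phi(f_0)[h]+o_P(1)\big),
\]
and the expectation of the left hand side is $(a_n/n)(D\Phi(f_0)[h]+o(1))$.
\end{theorem}

For example, $\mathcal H$ may be a H\"older ball of any order greater than one. Let $D_n$ be the number of distinct values among $\hat f_n(X_1),\dots,\hat f_n(X_n)$.

\begin{corollary}\label{cor:dof}
If $f_0\in C^1_+$, then
\[
\E D_n\sim a_n\Phi(f_0),\qquad \E\sum_{i=1}^n\big(\hat f_n(X_i)-f_0(X_i)\big)^2=o(a_n).
\]
\end{corollary}

\section{Discussion and applications}\label{sec:discussion}

By monotonicity, an error $t$ at $x_0$ forces an error of the same order on a cube with side of order $t$. In this way the global bound of \citet{HWCS2019} gives the pointwise rate $n^{-1/(d(d+2))}$, up to logarithms. Theorem~\ref{thm:point} multiplies the exponent by $d$ and has no logarithmic factor. No estimator can do better locally uniformly over isotonic functions. Indeed, a bump of suitable height and width of order $n^{-1/(d+2)}$ can be added to $f_0$ so that monotonicity is kept and the laws are contiguous. By contiguity the rate in probability from Theorem~\ref{thm:point} also holds under these alternatives. We do not prove a matching lower bound at a fixed smooth $f_0$, nor a pointwise limit law.

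If $h$ is isotonic and not constant, then $D\Phi(f_0)[h]>0$. Since $a_n/\sqrt n\to\infty$, the corresponding weighted mean of the fitted values is not $\sqrt n$-consistent, whereas the weighted mean of the responses is. Thus the plug-in property found by \citet{Soehl2015} in one dimension is already lost for two covariates, where it is missed by the factor $(\log n)^{3/4}$. Usual Wald intervals centred at such a functional have coverage tending to zero.

By \citet{MeyerWoodroofe2000}, $\E D_n$ is the number of degrees of freedom of the fit, and the expected residual sum of squares lies between $n-2\E D_n$ and $n-\E D_n$. Corollary~\ref{cor:dof} shows that it equals $n-(2+o(1))\E D_n$ when $d\ge2$. For $d\ge3$ the corollary also shows that the global risk at every $f_0\in C^1_+$ is of smaller order than the minimax rate $n^{-1/d}$. For $d=2$ and $f_0\in C^2\cap C^1_+$, Lemma~\ref{lem:risk} below gives the global risk $O(n^{-1/2})$ without a logarithm.

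The geometric mean appears because diagonal maps of determinant one preserve both the order and the law of a homogeneous Poisson process. The same invariance governs longest chains, see \citet{DeuschelZeitouni1995} and \citet{CEH2014}. Our proofs use it, and this is why the design is taken to be uniform. Designs with independent coordinates and smooth positive densities reduce to this case by transforming each coordinate.

Some further tools are borrowed. That the error of a least squares estimator over a large convex class is mainly bias was shown for global losses by \citet{KPR2023}. Lemma~\ref{lem:var} is a local variance bound in that spirit. Comparison with a touching barrier is classical for elliptic equations, and the splitting and gluing in Lemma~\ref{lem:glue} follows the pattern for Euclidean functionals in \citet{Yukich1998}. The exponent $3/4$ comes from the up-right matching theorem, which is stated in~\eqref{eq:shor}.

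\section{The derivative of the least squares criterion}\label{sec:deriv}

From now on $f$ is any isotonic function, $Y_i=f(X_i)+\eps_i$, the estimator is $\hat f$ and its error is $\hat u=\hat f-f$. Besides the \emph{binomial design} of Section~\ref{sec:results} we use the \emph{Poisson design}, in which the sample size is Poisson with real mean $n$. For an empty sample put $\hat f=0$. Statements hold for both designs unless one is specified.

Functions are identified with their vectors of values at the design points. We write $\langle g,h\rangle=\sum_ig(X_i)h(X_i)$ and $\|g\|^2=\langle g,g\rangle$. A set $A$ has volume $|A|$ and contains $\#A$ design points, and $\sum_A$ is the sum over these points. A set is \emph{upper} if its indicator is isotonic, and \emph{lower} if its complement is upper.

The derivative of the criterion $g\mapsto\frac12\|Y-g\|^2$ at the estimator is
\[
L(h)=\langle h,\hat f-Y\rangle=\langle h,\hat u\rangle-\langle h,\eps\rangle .
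\]
Part b) of the next lemma is the least squares form of Lemma~1 in \citet{Soehl2015}.

\begin{lemma}\label{lem:score}
a) For every $a\in\mathbb R$, every lower set $K$ and every upper set $U$,
\[
\sum_{K\cap\{\hat f>a\}}(Y_i-\hat f(X_i))\ \ge\ 0\ \ge\sum_{U\cap\{\hat f<a\}}(Y_i-\hat f(X_i)).
\]
b) If $\eta>0$ and both $f\pm\eta h$ are isotonic, then
\[
|L(h)|\le L(f)/\eta,\qquad L(f)=\langle\eps,\hat u\rangle-\|\hat u\|^2 .
\]
\end{lemma}

\begin{proof}
For isotonic $g$ and $t\ge0$ the function $\hat f+tg$ is isotonic, so $L(g)\ge0$. For any function $\psi$ the vector $\hat f+t\psi(\hat f)$ is isotonic on the design when $|t|$ is small, so $L(\psi(\hat f))=0$. Apply these facts to the indicators of the upper sets $\{\hat f>a\}\setminus K$ and $\{\hat f>a\}$ and subtract. This gives the first inequality in a), and the second is symmetric. For b) use $L(f\pm\eta h)\ge0$ and $L(f)=L(f-\hat f)$.
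\end{proof}

To evaluate $L$ we view it as the derivative of an optimal value. Let $\mathcal M$ be the cone of isotonic vectors and
\[
V(f)=\max_{g\in\mathcal M}\Big(\langle\eps,g-f\rangle-\tfrac12\|g-f\|^2\Big)
=\tfrac12\|\eps\|^2-\tfrac12\operatorname{dist}^2(f+\eps,\mathcal M).
\]
The maximum is attained at $\hat f$, and $0\le V(f)\le\frac12\|\eps\|^2$. The squared distance to a closed convex set is convex and continuously differentiable. Hence $V$ is concave, and
\begin{equation}\label{eq:V}
\frac{d}{dt}V(f+th)\Big|_{t=0}=L(h),\qquad V(f)=L(f)+\tfrac12\|\hat u\|^2 .
\end{equation}
Since $\mathcal M+g\subseteq\mathcal M$ for isotonic $g$, we also have
\begin{equation}\label{eq:mono}
V(f+g)\ge V(f)\quad\text{for isotonic }g .
\end{equation}
Write $b(n,f)$ and $\omega(n,f)$ for $\E V(f)$ in the binomial and the Poisson design. With $s(x)=x_1+\dots+x_d$, the sequence in Theorem~\ref{thm:bias} is
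\[
a_n=\omega(n,s).
\]

\begin{lemma}\label{lem:size}
The quotients $b(n,f)/n$ and $\omega(n,f)/n$ are non-increasing in $n$. For each $\theta\in(0,1)$ there is $c>0$ such that, for large $n$,
\[
\frac{\omega((1+\theta)n,f)}{(1+\theta)n}-e^{-cn}\le\frac{b(n,f)}n\le\frac{\omega((1-\theta)n,f)}{(1-\theta)n}+e^{-cn}.
\]
\end{lemma}

\begin{proof}
Use $\hat f$ as a competitor in each of the $n$ problems with one observation removed. Summing gives $(n-1)b(n,f)\le n\,b(n-1,f)$. If $M$ is Poisson with mean $n$, then $\omega(n,f)/n=\E[b(M+1,f)/(M+1)]$. The remaining claims follow from this identity, the bound $0\le b(n,f)/n\le1/2$ and Poisson tail bounds.
\end{proof}

\section{Bounding the estimator and its variance}\label{sec:bounds}

We use the scales
\[
N=n^{1/d},\qquad \rho=n^{-1/(d+2)},\qquad r=N^{-1/2},\qquad \vartheta=N^{-1/5}.
\]
Note that $1/N\ll\rho\le r\ll\vartheta$. The letter $\Lambda$ denotes a factor $C(\log n)^C$ which may change from line to line. Constants depend only on $d$, on any fixed parameters, and on upper and lower bounds for the quantities named in the assumptions. We take $n$ large throughout.

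An event is \emph{typical} if its probability is $1-O(n^{-10})$. The quantities considered below are bounded by polynomials of low degree in the sample size and $\max_i|\eps_i|$. By the Cauchy--Schwarz inequality, complements of typical events can therefore be ignored in their expectations.

\begin{lemma}\label{lem:disc}
Put $\Delta(A)=|\sum_A\eps_i|+|\#A-n|A||$. On a typical event, $\max_i|\eps_i|\le\Lambda$ and the following bounds hold for all upper sets $U$, all boxes $R$ and all points $z$ of the cube:
\begin{align}
\Delta(U\cap R)&\le\Lambda(1+n|R|)^{1-1/d},\label{eq:disc1}\\
\Delta(A)&\le\Lambda(1+n|A|)^{1-1/d}\quad\text{for }A=U\cap[0,z].\label{eq:disc2}
\end{align}
The same holds after the reflection $x\mapsto\one-x$, where $\one=(1,\dots,1)$.
\end{lemma}

\begin{proof}
Apply Bernstein's inequality and a union bound to the boxes with corners on a grid of mesh $1/\lceil n\rceil$. Any other box differs from one of these within $2d$ grid slabs, each of which typically contains at most $\Lambda$ points. So typically $\max_i|\eps_i|\le\Lambda$ and $\Delta(R)\le\Lambda(1+n|R|)^{1/2}$ for all boxes $R$.

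If $n|R|\le1$, then $\#R\le\Lambda$ and \eqref{eq:disc1} is clear. Otherwise subdivide $R$ dyadically up to a level $J$ with $2^{Jd}\asymp n|R|$. Cells of level $j$ on a common diagonal are totally ordered, so at most one of them meets both $U$ and its complement. Hence at most $d2^{j(d-1)}$ cells of level $j$ do so. The set $U\cap R$ is thus a disjoint union of $O(2^{j(d-1)})$ full cells at each level $j\le J$ and of $O(2^{J(d-1)})$ parts of cells of level $J$. Each part contributes at most $\Lambda$. Summing gives
\[
\Delta(U\cap R)\le\Lambda\sum_{j\le J}2^{j(d-1)}\big(n|R|2^{-jd}\big)^{1/2}\le\Lambda(n|R|)^{1-1/d}.
\]

For \eqref{eq:disc2}, partition $[0,z]$ according to the dyadic intervals $(2^{-j-1},2^{-j}]$ containing $z_k-x_k$, with a last interval $[0,2^{-j}]$ of length at most $1/n$. There are $O(\log^dn)$ boxes. If such a box $R$ meets $A$ at $x$, then $A\supseteq[x,z]$, so $|R|\le|A|$ or $|R|\le1/n$. Now sum \eqref{eq:disc1} over the boxes that meet $A$.
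\end{proof}

Integrating \eqref{eq:disc1} over level sets shows that, for all boxes $R$ and all isotonic $g$ on $R$,
\begin{equation}\label{eq:layer}
\Big|\sum_R\eps_ig(X_i)\Big|\le\Lambda\|g\|_\infty(1+n|R|)^{1-1/d}.
\end{equation}
Let $\Gamma_t$ be the set of points of the cube within distance $t$ of its boundary.

\begin{lemma}\label{lem:apriori}
a) On a typical event, for all $x\le z$,
\[
\max\big(\hat f(x)-f(z),\ f(x)-\hat f(z)\big)\le\Lambda\big(1+n|[x,z]|\big)^{-1/d}.
\]
b) Let $f$ be Lipschitz. There is $\delta=\Lambda r$ such that typically $|\hat u|\le\delta$ outside $\Gamma_r$. For $t\ge r$,
\begin{equation}\label{eq:strip}
\E\sum_{\Gamma_t}\hat u(X_i)^2\le\Lambda\,t\,n^{1-1/d}.
\end{equation}
If $\bar u$ is $\hat u$ truncated at $\pm\delta$, then $f+\bar u$ is isotonic and typically
\begin{equation}\label{eq:clamp}
|\langle\eps,\hat u\rangle|+|\langle\eps,\bar u\rangle|\le\Lambda n^{1-1/d},\qquad
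|\langle\eps,\hat u-\bar u\rangle|\le\Lambda n^{1-1/d}N^{-1/4}.
\end{equation}
\end{lemma}

\begin{proof}
a) By symmetry it suffices to bound $\hat f(x)-f(z)$. Let $\Lambda_0$ be the factor in Lemma~\ref{lem:disc} and let $v=n|[x,z]|$. If $v\le(4\Lambda_0)^d$, use $\|\hat f\|_\infty\le\|f\|_\infty+\max_i|\eps_i|$. Otherwise suppose that $\hat f(x)>f(z)+t$ with $t>0$, and put $A=\{\hat f>f(z)+t\}\cap[0,z]$. This set contains $[x,z]$, so \eqref{eq:disc2} gives $\#A\ge n|A|/2$. By Lemma~\ref{lem:score}a),
\[
t\,\#A\le\sum_A\eps_i\le2\Lambda_0(n|A|)^{1-1/d}.
\]
Therefore $t\le4\Lambda_0v^{-1/d}$.

b) Let $x_k^*=\max(1/n,\min(x_k,1-x_k,r))$. In a) move each coordinate of $x$ by $r$, or up to the boundary if that is closer. Since $r=(nr^d)^{-1/d}$, we obtain
\[
|\hat u(x)|\le\Lambda\,(n\,x_1^*\cdots x_d^*)^{-1/d}.
\]
This equals $\Lambda r$ outside $\Gamma_r$. Moreover $\int_0^t(x_k^*)^{-2/d}dx_k\le\Lambda tr^{-2/d}$ for $r\le t\le1$, which yields \eqref{eq:strip}.

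The function $f+\bar u$ is the median of the isotonic functions $f-\delta$, $\hat f$ and $f+\delta$, so it is isotonic. The first bound in \eqref{eq:clamp} follows from \eqref{eq:layer}. The difference $\hat u-\bar u=\hat f-(f+\bar u)$ vanishes outside $\Gamma_r$, which is a disjoint union of at most $3^d$ boxes of volume at most $r$. Since $r^{1-1/d}\le N^{-1/4}$, the second bound follows from \eqref{eq:layer} as well.
\end{proof}

The error $\delta$ is too large for Theorem~\ref{thm:point}. The next lemma shows that fluctuations around the mean are much smaller. Let $\tilde f$ be $\hat f$ truncated at $\pm B$, where $B=\|f\|_\infty+1$.

\begin{lemma}\label{lem:var}
For bounded measurable $h$ the statistic $T=\langle h,\tilde f-f\rangle$ satisfies $\Var T\le Cn\int h^2$.
\end{lemma}

\begin{proof}
For isotonic $g$ with $|g|\le B$ we have
\[
\langle Y-\tilde f,g-\tilde f\rangle=-L(g)+L(\tilde f)+\langle\hat f-\tilde f,g-\tilde f\rangle\le0,
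\]
because $L(g)\ge0$, $L(\tilde f)=0$ and the last sum is termwise non-positive. So $\tilde f$ is the projection of $Y$ onto the convex set $\mathcal M\cap\{|g|\le B\}$. Projections are contractions, hence $\sum_i(\partial T/\partial Y_i)^2\le\|h\|^2$ almost everywhere.

Let $T^{(i)}$ be the statistic computed without observation $i$. Then $\Var T\le\E\sum_i(T-T^{(i)})^2$. This is the Efron--Stein inequality in the binomial design \citep{BLM2013}, and it is the Poincar\'e inequality combined with the Mecke formula in the Poisson design \citep{LastPenrose2017}.

Extend the truncated fit without observation $i$ isotonically to $X_i$ by a value $y_i^*\in[-B,B]$ that does not depend on $\eps_i$. If $Y_i$ were equal to $y_i^*$, this extension would be the projection of the full data. So, viewing $T$ as a function $G$ of $\eps_i$ alone and putting $t_i=y_i^*-f(X_i)\in[-2B,2B]$,
\[
T-T^{(i)}=G(\eps_i)-G(t_i)+h(X_i)t_i .
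\]
The Gaussian Poincar\'e inequality gives $\Var G(\eps_i)\le\E G'(\eps_i)^2$. The normal density is bounded below on $[-2B,2B]$. Comparing both $G(t_i)$ and $\E G(\eps_i)$ with the average of $G$ over this interval therefore gives $(G(t_i)-\E G(\eps_i))^2\le C\,\E G'(\eps_i)^2$. Here all expectations are over $\eps_i$ only. Summing over $i$ yields $\Var T\le C\,\E\|h\|^2$.
\end{proof}

\section{Putting the bounds together}\label{sec:proofs}

Lemma~\ref{lem:score} controls the bias on average over the cube, and Lemma~\ref{lem:var} controls the fluctuations. Together they produce one point at which the estimator does not overshoot by more than the desired rate.

\begin{proposition}\label{prop:good}
Let $f\in C^1_+$ and $K>0$. In the Poisson design there is a deterministic point $y=y_n\in[1/3,2/3]^d$ with
\[
\E\big(\hat f(y+K\rho\one)-f(y)\big)_+^2\le C\rho^2 .
\]
\end{proposition}

\begin{proof}
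Put $R_y=y+[K\rho,(K+1)\rho]^d$ and $T_y=\sum_{R_y}(\tilde f-f)(X_i)$. Note that $n|R_y|=\rho^{-2}$. Fix a Lipschitz probability density $\chi$ supported in $[1/3,2/3]^d$ and let $h(x)=\rho^{-d}\int\chi(y)1_{R_y}(x)\,dy$. This is an average of translates of $\chi$. Hence $f\pm\eta h$ are isotonic for a constant $\eta>0$.

Typically $\tilde f=\hat f$ on $[1/4,3/4]^d$. By Lemma~\ref{lem:score}b) and \eqref{eq:clamp},
\[
\int\chi(y)\,\E T_y\,dy=\rho^d\big(\E L(h)+o(1)\big)\le\rho^d\Lambda n/N=\rho^{-2}\Lambda/N\le\rho^{-1}.
\]
Choose $y\in[1/3,2/3]^d$ with $\E T_y\le\rho^{-1}$. Lemma~\ref{lem:var} then gives $\E(T_y)_+^2\le C\rho^{-2}$. Typically $\#R_y\ge\rho^{-2}/2$, and by monotonicity
\[
\hat f(y+K\rho\one)\le\frac1{\#R_y}\sum_{R_y}\hat f(X_i)\le f(y)+C\rho+2\rho^2(T_y)_+ .\qedhere
\]
\end{proof}

We have no control over the position of this point. We therefore apply the proposition to an auxiliary function $F$ for which $\gm(\nabla F)$ is constant. Any point can then be moved to $x_0$ by a diagonal map that matches both the gradient and the intensity of the design.

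\begin{proposition}\label{prop:point}
Let $f$ be isotonic with $|f|\le B_0$. Suppose that $x_0+[-2\vartheta,2\vartheta]^d\subseteq[0,1]^d$, that $f$ is $C^2$ on this set with second derivatives bounded by $B_0$, and that $1/B_0\le\partial_kf(x_0)\le B_0$ for all $k$. Then $\E\hat u(x_0)^2\le C\rho^2$, where $C$ depends only on $B_0$ and $d$.
\end{proposition}

\begin{proof}
By the reflection $(X,Y)\mapsto(\one-X,-Y)$ it suffices to bound $\E\hat u(x_0)_+^2$. Put $p=\nabla f(x_0)$ and $Q=x_0+[-\vartheta,\vartheta]^d$.

\emph{The barrier.} For a small constant $\tau\in(0,1)$ let
\[
F(x)=-\tau d\gm(p)\gm(2\one-x),\qquad x\in[0,1]^d .
\]
Then $\partial_kF(x)=\tau\gm(p)\gm(2\one-x)/(2-x_k)$. So $F\in C^1_+$ and $\gm(\nabla F)\equiv\tau\gm(p)$. Let $K=2B_0^2/\tau$, and let $y$ be the point given by Proposition~\ref{prop:good} for $F$ and the intensity $m=n\tau^d$. Define
\[
S(x)=y+\operatorname{diag}\big(p_k/\partial_kF(y)\big)(x-x_0),\qquad g=F\circ S-F(y)+f(x_0).
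\]
The map $S$ preserves the order. Its diagonal entries are at most $K$ and its determinant is $\tau^{-d}$.

Write $z=x-x_0$, $t=\sum_kp_kz_k$ and $\beta=\tau d\gm(p)\gm(2\one-y)\asymp\tau$. Then
\[
g(x)-f(x_0)=\beta\Big(1-\prod_k(1-dp_kz_k/\beta)^{1/d}\Big)
=t+\frac{d\sum_kp_k^2z_k^2-t^2}{2\beta}+O_\tau(|z|^3).
\]
Since $|f(x)-f(x_0)-t|\le dB_0|z|^2$, we can fix $\tau$, depending only on $B_0$ and $d$, so that on $Q$
\begin{equation}\label{eq:touch}
g-f\ge|z|^2-Ct^2,\qquad |f-f(x_0)-t|+|g-f(x_0)-t|\le C|z|^2 .
\end{equation}

\emph{The coupling.} Map the design points in $Q$ by $S$ and keep their errors. Outside $S(Q)\subseteq[1/4,3/4]^d$ add an independent Poisson sample of intensity $m$ with new errors. Let $\hat F$ be the least squares estimator from this sample with regression function $F$, and put $\hat g=\hat F\circ S-F(y)+f(x_0)$.

In the Poisson design the new sample is Poisson with intensity $m$. In the binomial design its law has a bounded density with respect to that law. Indeed, the ratio of the binomial to the Poisson probability of $\#Q=j$ is
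\[
\frac{P(\mathrm{Poi}(n(1-|Q|))=n-j)}{P(\mathrm{Poi}(n)=n)}\le C .
\]
So Proposition~\ref{prop:good} and Lemma~\ref{lem:apriori} apply to $\hat F$, with larger constants. By Lemma~\ref{lem:apriori}a) we may work on a typical event on which $|\hat f-f|\le\delta$ and $|\hat g-g|\le\delta$ on $Q$, with $\delta=\Lambda r$. We may also assume that $[x_0,x_0+\rho\one]$ contains a design point $x'$.

\emph{The comparison.} We claim that $\hat f(x')\le\hat g(x')+\eta$ for $\eta=C_1\delta^2$ and a large constant $C_1$. If not, choose $a$ with $\hat g(x')+\eta<a<\hat f(x')$. Then $|a-f(x_0)|\le C\delta$, and
\[
A=\{x\in Q:\hat g(x)+\eta<a<\hat f(x)\}
\]
contains $x'$. On $A$ we have $g-\delta<a<f+\delta$. By \eqref{eq:touch} this implies $|t|\le C(\delta+|z|^2)$ and $|z|^2\le2\delta+Ct^2$. As $|z|=O(\vartheta)$, it follows that
\begin{equation}\label{eq:local}
|z|^2\le3\delta,\qquad |t|\le C\delta,\qquad f-g\le C\delta^2\le\eta\qquad\text{on }A .
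\end{equation}
The constants $C$ here do not depend on $C_1$, which justifies the last inequality. Since $\sqrt\delta=o(\vartheta)$, the set $A$ stays away from the boundary of $Q$.

Let $K_A$ be the lower set generated by $A$ in $[0,1]^d$. Suppose that $x\le x''\in A$ and $\hat f(x)>a$. By monotonicity of $\hat f$ and $\hat g$, every point of the segment from $x''$ to $x$ that lies in $Q$ also lies in $A$. The segment therefore cannot reach the boundary of $Q$, and $x\in A$. This proves $A=K_A\cap\{\hat f>a\}$. In the same way, $A$ is the intersection of $\{\hat g<a-\eta\}$ with an upper set in the domain of $\hat g$. Lemma~\ref{lem:score}a), applied to both samples, gives
\[
\sum_A\big(f(X_i)+\eps_i-\hat f(X_i)\big)\ge0\ge\sum_A\big(g(X_i)+\eps_i-\hat g(X_i)\big).
\]
The errors cancel, and $\sum_A(f-g)\ge\sum_A(\hat f-\hat g)>\eta\,\#A$. This contradicts \eqref{eq:local} and proves the claim.

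Put $\rho_m=m^{-1/(d+2)}$, so that $\rho\le\rho_m\le C\rho$. Since $x_0\le x'$ and $S(x')\le y+K\rho_m\one$, the claim yields
\[
\hat u(x_0)\le\hat F(y+K\rho_m\one)-F(y)+\eta .
\]
Finally $\eta=\Lambda/N=o(\rho)$, and Proposition~\ref{prop:good} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:point}]
An isotonic function on the closed cube is bounded. Hence Proposition~\ref{prop:point} applies to $f_0$, with a fixed $B_0$, for all large $n$.
\end{proof}

For Theorem~\ref{thm:bias} we determine the asymptotics of $\E V(f)$ and then differentiate. Put
\[
e_n=n^{d/(d+2)}+n^{1-1/d}N^{-1/6}.
\]
For $d=2$ we have $e_n\asymp\sqrt n$. For $d\ge3$ the ratio $e_n/n^{1-1/d}$ decays like a power of $n$.

\begin{lemma}\label{lem:risk}
If $f\in C^2([0,1]^d)\cap C^1_+$, then $\E\|\hat u\|^2\le Ce_n$. Consequently, for each $\lambda>0$,
\[
\omega(n,\lambda s)=\lambda a_n+O(e_n).
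\]
\end{lemma}

\begin{proof}
The contribution of $\Gamma_{3\vartheta}$ is $O(e_n)$ by \eqref{eq:strip}. Cover the rest of the cube by $O(\rho^{-d})$ cubes of side $\rho$, each of which typically contains at most $2n\rho^d$ points. On such a cube $|\hat u|$ is at most $C\rho$ plus the sum of its values at the lowest and the highest corner. By Proposition~\ref{prop:point} these cubes contribute $O(n\rho^2)=O(e_n)$.

For $f=\lambda s$ the identities \eqref{eq:V} give
\[
\frac{d}{d\lambda}\frac{\omega(n,\lambda s)}\lambda=-\frac{\E\|\hat u\|^2}{2\lambda^2}.
\]
The first claim holds uniformly for $\lambda$ in compact subsets of $(0,\infty)$, so integration gives the second.
\end{proof}

For a box $R$ let $V_R(f)$ be the optimal value computed from the observations in $R$ only.

\begin{lemma}\label{lem:glue}
Let $f\in C^1_+$, and partition the cube by a fixed regular grid into congruent boxes $R$. In the Poisson design,
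\[
\omega(n,f)=\sum_R\E V_R(f)+O(e_n).
\]
\end{lemma}

\begin{proof}
Dropping the constraints between different boxes gives $V(f)\le\sum_RV_R(f)$. For the converse take the boxes closed on the left. Let $u$ be the function that equals, on each $R$, the error of the estimator computed in $R$. Let $\bar u$ be its truncation at $\pm\delta$. After rescaling, Lemma~\ref{lem:apriori}b) applies in each box, with a common $\delta=\Lambda r$.

Let $c=\min_{k,x}\partial_kf(x)$, $\eta=N^{-1/4}$ and $w=2\delta/(c\eta)$. Define $\psi(x)=\sum_k\psi_k(x_k)$ as follows. The function $\psi_k$ equals $2\delta$ at the left end of each grid interval, decreases linearly to zero over a length $w$, and vanishes on the rest of the interval. Put
\[
g=f+(1-\eta)\bar u+\psi=(1-\eta)(f+\bar u)+(\eta f+\psi).
\]
Both terms on the right are isotonic within each box. Across a grid hyperplane $\bar u$ drops by at most $2\delta$, while $\psi$ rises by $2\delta$. So $g$ is isotonic on the cube and is a competitor in $V(f)$.

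As $\psi$ is deterministic, $\E\langle\eps,\psi\rangle=0$. Thus \eqref{eq:clamp} gives
\[
\E\langle\eps,g-f\rangle\ge\E\langle\eps,u\rangle-\Lambda n^{1-1/d}N^{-1/4}.
\]
Where $\psi=0$ we have $|g-f|\le|u|$. Elsewhere $|g-f|\le C\delta$, on a set of volume $O(w)$. Hence
\[
\E\|g-f\|^2\le\E\|u\|^2+Cnw\delta^2\le\E\|u\|^2+\Lambda n^{1-1/d}N^{-1/4}.
\]
Since $\sum_RV_R(f)=\langle\eps,u\rangle-\frac12\|u\|^2$, the lemma follows.
\end{proof}

For $d=2$ we use the up-right matching theorem. If $X_1,\dots,X_m$ are independent and uniform on the square and $\sigma_1,\dots,\sigma_m$ are independent symmetric signs, independent of the points, then
\begin{equation}\label{eq:shor}
\E\max_{U\text{ upper}}\sum_{X_i\in U}\sigma_i\asymp\sqrt m\,(\log m)^{3/4},\qquad m\ge2 .
\end{equation}
The lower bound is due to \citet{Shor1986}, the upper bound to \citet{LeightonShor1989} and \citet{RheeTalagrand1988}. By Hall's theorem the maximum is the number of plus points left over by a largest up-right matching, which is how the result is usually stated.

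\begin{lemma}\label{lem:order}
For $d=2$ we have $a_n\asymp\sqrt n(\log n)^{3/4}$, and for $d\ge3$ we have $a_n\ge cn^{1-1/d}$ with $c>0$. In particular $e_n=o(a_n)$ and $\sqrt n=o(a_n)$.
\end{lemma}

\begin{proof}
Let $W(m)=\E\max_U\sum_U\eps_i$ in the Poisson design with intensity $m$. For $d=2$ the order in \eqref{eq:shor} carries over to $W(m)$. For the lower bound write $\eps_i=\sigma_i|\eps_i|$ and apply Jensen's inequality to the $|\eps_i|$. For the upper bound write $|\eps_i|=\int_0^\infty1\{|\eps_i|>t\}\,dt$ and apply \eqref{eq:shor} to each thinned sample. The result is integrable in $t$ because $\int_0^\infty P(|\eps_1|>t)^{1/2}dt<\infty$.

Divide the cube into cells of side $\theta$, indexed by $j\in\{0,\dots,1/\theta-1\}^d$. In cell $j$ choose an upper set $U_j$ maximising the sum of the errors, and put $g=\theta(j_1+\dots+j_d+1_{U_j})$ there. Then $g$ is isotonic and $|g-s|\le d\theta$. Therefore
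\[
a_n\ge\theta^{1-d}W(n\theta^d)-Cn\theta^2 .
\]
The lower bounds follow on taking $\theta=1/\lceil N\rceil$ for $d\ge3$ and $\theta=1/\lceil n^{1/4}\rceil$ for $d=2$.

For the upper bound let $d=2$ and $f=s$. The isotonic function $s+\bar u$ takes values in $[-1,3]$. By \eqref{eq:clamp} and integration over its level sets,
\[
a_n\le\E\langle\eps,\hat u\rangle\le\E\langle\eps,s+\bar u\rangle+o(\sqrt n)\le4W(n)+o(\sqrt n).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:value}
For every $f\in C^1_+$ we have $b(n,f)\sim a_n\Phi(f)$. For $d\ge3$ the sequence $\kappa_n=a_n/n^{1-1/d}$ has a finite positive limit.
\end{proposition}

\begin{proof}
Let $k_1,\dots,k_d$ be positive integers with product $M$, let $\lambda>0$, and let $f(x)=\lambda\sum_jk_jx_j$. Partition the cube into $M$ boxes with sides $1/k_j$. Each box rescales to the unit cube with intensity $n/M$ and regression function $\lambda s$ plus a constant. Lemmas~\ref{lem:glue} and~\ref{lem:risk} give
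\begin{equation}\label{eq:scale}
\omega(n,f)=M\lambda\,a_{n/M}+O(e_n).
\end{equation}
Taking $k_1=\dots=k_d=k$ and $\lambda=1/k$, we find for every fixed integer $k$ that
\begin{equation}\label{eq:kappa}
\kappa_n-\kappa_{n/k^d}=O(e_n/n^{1-1/d})=o(\kappa_n).
\end{equation}
Hence $\kappa_{tn}/\kappa_n\to1$ whenever $t^{1/d}$ is rational. Since $a_n/n$ is monotone by Lemma~\ref{lem:size}, this extends to all $t>0$. Thus
\begin{equation}\label{eq:regvar}
a_{tn}\sim t^{1-1/d}a_n,\qquad t>0 .
\end{equation}

For $d\ge3$ the errors in \eqref{eq:kappa} with $k=2$ are summable along $n=2^{dj}t$, uniformly in $t\in[1,2^d]$. So $\kappa_{2^{dj}t}$ converges uniformly in $t$ as $j\to\infty$. The limit does not depend on $t$ by \eqref{eq:regvar}, and it is positive by Lemma~\ref{lem:order}.

By \eqref{eq:scale} and \eqref{eq:regvar}, a linear function whose gradient $p$ has positive rational entries satisfies $\omega(n,f)\sim\gm(p)a_n$. On a cube $R$ of side $1/k$ rescaling then gives
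\[
\E V_R(f)\sim k^{-1}\gm(p)\,a_{n/k^d}\sim|R|\gm(p)\,a_n .
\]

Now let $f\in C^1_+$ be arbitrary, and partition the unit cube into cubes $R$ of side $1/k$. Choose positive rational vectors with $p_R^-\le\nabla f\le p_R^+$ on $R$, such that $\max_R|p_R^+-p_R^-|\to0$ as $k\to\infty$. By \eqref{eq:mono}, $V_R(f)$ lies between the values for the linear functions with gradients $p_R^\pm$. By Lemma~\ref{lem:glue}, all limit points of $\omega(n,f)/a_n$ therefore lie between the two sums $\sum_R|R|\gm(p_R^\pm)$. Letting $k\to\infty$ gives $\omega(n,f)\sim a_n\Phi(f)$. Lemma~\ref{lem:size} and \eqref{eq:regvar}, with $\theta\to0$, transfer this to $b(n,f)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bias}]
The order of $a_n$ is given by Lemma~\ref{lem:order} and Proposition~\ref{prop:value}. Fix $h\in C^1([0,1]^d)$. For $t$ near zero we have $f_0+th\in C^1_+$. The concave functions $t\mapsto b(n,f_0+th)/a_n$ converge pointwise to the differentiable function $t\mapsto\Phi(f_0+th)$. Hence their derivatives at zero converge, and by \eqref{eq:V}
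\begin{equation}\label{eq:mean}
\E\langle h,\hat u\rangle/a_n=\E L(h)/a_n\to D\Phi(f_0)[h].
\end{equation}

With $T$ as in Lemma~\ref{lem:var} we have $\langle h,\hat u\rangle=T+\langle h,\hat f-\tilde f\rangle$ and $\Var T=O(n)=o(a_n^2)$. Typically $\hat f-\tilde f$ vanishes outside $\Gamma_r$, and always $|\hat f-\tilde f|\le\hat u^2$. So \eqref{eq:strip} gives $\E|\langle h,\hat f-\tilde f\rangle|=o(a_n)$. Also $\langle h,\eps\rangle=O_P(\sqrt n)$. Therefore both $\langle h,\hat u\rangle/a_n$ and $L(h)/a_n$ converge to $D\Phi(f_0)[h]$ in probability.

Finally, Lemma~\ref{lem:score}b) gives $|L(h)-L(h')|\le C\|\nabla(h-h')\|_\infty L(f_0)$ for all $h,h'\in C^1([0,1]^d)$, and $L(f_0)=O_P(a_n)$. The functional $D\Phi(f_0)$ is continuous on $C^1([0,1]^d)$. Approximating $\mathcal H$ by a finite net proves the uniform statement.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dof}]
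Since $D\Phi(f_0)[f_0]=\Phi(f_0)$, Proposition~\ref{prop:value} and \eqref{eq:mean} show that $\E V(f_0)$ and $\E L(f_0)$ are both asymptotic to $a_n\Phi(f_0)$. By \eqref{eq:V} we get $\E\|\hat u\|^2=o(a_n)$. Lemma~\ref{lem:score}b) then gives $\E\langle\eps,\hat u\rangle\sim a_n\Phi(f_0)$.

Near almost every $Y$, the projection onto $\mathcal M$ averages the responses over the blocks of a fixed partition, and different blocks have different averages. Its divergence is therefore $D_n$. Stein's identity gives $\E\langle\eps,\hat u\rangle=\E D_n$, as in \citet{MeyerWoodroofe2000}.
\end{proof}

\end{document}
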